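# Linear stability of Schwarzschild black holes in every dimension, with the sharp decay rate of the metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schwarzschild–Tangherlini black hole is linearly stable in every spacetime dimension $D\ge4$, with no symmetry assumption on the perturbation. Modulo gauge, the metric perturbation decays to a linearized Kerr or Myers–Perry metric, uniformly up to the horizon and null infinity. For localized data the local rate is $\tau^{-7}$ if $D=4$, $\tau^{-D-2}$ if $D$ is odd, and $\tau^{4-3D}$ if $D\ge6$ is even. We find the leading term and show that no choice of gauge improves these rates.

## 1. Introduction

### 1.1 Previous results

Hung and Keller [HK] proved $\tau^{-1}$ decay for three connection coefficients $\alpha,\beta,\gamma$ of axisymmetric axial perturbations of four-dimensional Schwarzschild spacetime.

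**Dimension four.** Full linear stability is due to Dafermos, Holzegel and Rodnianski [DHR]; see [HKW1, J, Hu] for other gauges. Kerr is now known to be linearly stable [ABBM, HHV] and nonlinearly stable [KS, Hi2, Sz]; see also [DHRT]. The sharp rates predicted by Price [Pr] are known for scalar waves [AAG, Hi1] and for the Teukolsky curvature scalars [MZ, Mi], whose local rate is $\tau^{-7}$. Local $t^{-6}$ decay for the Regge–Wheeler equation was proved in [DSS].

**Higher dimensions.** Kodama and Ishibashi found master equations and proved mode stability [KI, IK]. The strongest result I know is that of Hung, Keller and Wang [HKW2]. They prove that the master quantities have bounded energy for all $D$, and that the energy decays like $\tau^{-2}$ **when $D\le6$**. They leave open decay for $D\ge7$, and control of the metric for every $D\ge5$. Scalar waves are treated in [Sc, LM, LO, Pe], and five-dimensional Maxwell fields in [Ma]. The higher-dimensional tail exponents were predicted heuristically in [CYDL, BCR].

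### 1.2 Results

Let $D=n+2$ with $n\ge2$, and normalize the horizon radius to $1$. The metric is
$$g=q+r^2\mathring g,\qquad q=f(-dt^2+dx^2),\qquad f=1-\mu,\quad \mu=r^{1-n},\quad dx=dr/f,$$
where $\mathring g$ is the round metric on $S^n$.

Fix a smooth nondecreasing function $\theta(r)$ equal to $-1$ on $[1,2]$, to $0$ on $[3,4]$, and to $1$ on $[5,\infty)$. Put $\tau=t-\int\theta\,dx$. Then
$$q=-f\,d\tau^2-2\theta\,d\tau\,dr+f^{-1}(1-\theta^2)\,dr^2 .$$
We work on $\mathcal Q\times S^n$, where $\mathcal Q=\{\tau\ge0,\ r\ge1\}$. The slices $\Sigma_\tau$ run from the future horizon to future null infinity. We write $T=1+\tau$ and $v=t+x$.

In coordinates $y=(\tau,r)$ and $z\in S^n$, write a perturbation as
$$h=h_{ab}\,dy^ady^b+2r\,h_{ai}\,dy^adz^i+r^2h_{ij}\,dz^idz^j .$$
Norms and derivatives of $h$ refer to these coefficients, viewed as tensors on the unit sphere. Up to gauge, the linearized Myers–Perry solutions (Kerr, if $n=2$) are
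$$\dot g=r^{1-n}(c\,dv^2+2\,dv\,\Omega),$$
with $c$ constant and $\Omega$ a Killing one-form of $S^n$.

Each spherical harmonic mode of degree $\ell\ge2$ of a solution $h$ has a gauge-invariant master function $\Phi$ on $\mathcal Q$, defined in §2. We measure the data by
$$\|\Phi\|_{\kappa,N}=\sum_{i+j\le N}\sup_{r\le5}|\partial_r^i\partial_\tau^j\Phi(0,r)|+\sum_{1\le i\le N}\sup_{r\ge5}r^\kappa|(r\partial_r)^i\Phi(0,r)|,$$
and we set $\|h\|_{\kappa,N}=\sup_{\rm modes}\ell^N\|\Phi\|_{\kappa,N}$.

The data are *localized* if, for some $R\ge5$, every $\Phi(0,r)$ vanishes for $r\ge R$. For smooth $h$, all the norms are then finite. By finite speed of propagation, compactly supported data on $\{t=0\}$, as in [HK], are localized after a time translation. Define
$$\delta=\begin{cases}1,&n=2,\\0,&n\text{ odd},\\2n-2,&n\ge4\text{ even},\end{cases}\qquad P_D=n+4+\delta=\begin{cases}7,&D=4,\\D+2,&D\text{ odd},\\3D-4,&D\ge6\text{ even}.\end{cases}$$

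**Theorem 1 (stability).** Let $D\ge4$. Every smooth solution $h$ of the linearized vacuum equations on $\mathcal Q\times S^n$ has a smooth decomposition
$$h=\dot g+\mathcal L_Xg+\check h,$$
where $\check h$ depends only on the master functions, and linearly. Assume that either

* (a) $0<\kappa<\frac n2+2$ and $\|h\|_{\kappa,N}<\infty$ for all $N$, or
* (b) the data are localized and $\kappa=\frac n2+2+\delta$.

Then for all $i,j,k$, on all of $\mathcal Q\times S^n$,
$$|(r\partial_r)^i\partial_\tau^j\mathring\nabla^k\check h|\le C\,\|h\|_{\kappa,N}\,\frac{r^2}{T^{\kappa+j}\,(T+r)^{n/2+2}} .$$
Here $C$ and $N$ depend only on $n,\kappa,i,j,k$, and on $R$ in case (b).

**Theorem 2 (sharpness).** For localized data, $\tau^{P_D}\check h(\tau,\cdot)$ converges in $C^\infty_{\rm loc}([1,\infty)\times S^n)$ to a stationary solution $h_\infty$ supported on $\ell=2$. In every dimension the linear map $h\mapsto h_\infty$ is nonzero. If $h_\infty\neq0$, then for every smooth $X'$, every linearized Myers–Perry solution $\dot g'$ and every $r\ge1$,
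$$\liminf_{\tau\to\infty}\ \tau^{P_D}\sum_{i+j\le2}\sup_{S^n}\big|\partial_r^i\partial_\tau^j(h-\dot g'-\mathcal L_{X'}g)\big|(\tau,r)>0 .$$

To my knowledge, the following are new:

1. quantitative decay of gravitational perturbations for $D\ge7$;
2. linear stability at the level of the metric for all $D\ge5$;
3. the sharp rate and leading term for the metric in all dimensions. For $D=4$ the exponent was known for curvature scalars.

In the setting of [HK], the quantities $\alpha,\beta,\gamma$ are, mode by mode, multiples of $r^{-1}\Phi_t$, $r^{-1}\Phi$ and $r^{-2}(r\Phi)_x$. Proposition 12 therefore replaces their bound $\tau^{-1}$ by $r^2T^{-4}(T+r)^{-3}$. This is $O(\tau^{-5})$ uniformly and $O(\tau^{-7})$ locally.

The results are linear, and I do not optimize the number of derivatives lost.

### 1.3 Method and conventions

I use the red-shift and $r^p$ estimates of Dafermos and Rodnianski [DR1, DR2], commuted as in [Sc, Mo]. I also use time integrals and elliptic estimates in the manner of [AAG, MZ, G]. The reduction in §2 recovers the equations of [KI], by an argument modelled on the four-dimensional one in [ST].

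Three further steps give the new results. Lemma 7 derives a Morawetz estimate for each mode from a positive static solution, which removes the restriction $D\le6$. Lemma 11 proves, for these equations, the even-dimensional cancellation observed in [BCR], and shows that the next term survives. Proposition 13 obtains the leading term from Wiener's Tauberian theorem.

We write $A\lesssim B$ if $A\le C\ell^CB$, with $C$ independent of the mode, the solution and the point. The class $S^s$ consists of smooth $\psi(r)$ with $(r\partial_r)^i\psi=O(r^s)$ for all $i$. The derivatives $\partial_t,\partial_x$ refer to the chart $(t,x)$, and $\partial_\tau,\partial_r$ to the chart $(\tau,r)$. Thus $\partial_\tau=\partial_t$ and $f\partial_r=\partial_x+\theta\partial_t$. We put $\partial_\pm=\partial_t\pm\partial_x$.

## 2. Reduction to master equations

Let $\nabla$, $\Box$ and $\epsilon=d\tau\wedge dr$ be the connection, wave operator and volume form of $q$. In this section $r_a=\nabla_ar$ and $\psi'=r^a\nabla_a\psi$. We have $r'=f$ and $\nabla_ar_b=\frac12f_rq_{ab}$. Put
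$$\lambda=\ell(\ell+n-1),\quad m=\lambda-n,\quad H=m+\tfrac12n(n+1)\mu,\quad \nu=\ell+\tfrac n2,\quad\Lambda=\nu(\nu-1).$$

### 2.1 The linearized equations

Expand $h$ in real, $L^2$-normalized scalar harmonics $Y$, divergence-free vector harmonics $Y_i$, and transverse traceless tensor harmonics $Y_{ij}$. The last occur only for $n\ge3$ and $\ell\ge2$. Each mode is itself a solution.

The gauge one-form $X=\xi_aY\,dy^a+r^2\eta\,dY$ gives
$$\mathcal L_Xg=2\nabla_{(a}\xi_{b)}Y\,dy^ady^b+2(\xi_a+r^2\nabla_a\eta)\,dy^adY+2r\,\xi^ar_aY\mathring g+2r^2\eta\mathring\nabla^2Y. \tag{2.1}$$
The one-form $X=r^2\eta Y_i\,dz^i$ gives $2r^2d\eta\,Y_i\,dz^i+2r^2\eta\mathring\nabla_{(i}Y_{j)}dz^idz^j$. So for $\ell\ge2$, a unique gauge transformation puts each mode into one of the three forms below. I take their field equations from [KIS]; see also [KI, §§2, 5].

**Tensor type.** Here $h=r^2\zeta\,Y_{ij}dz^idz^j$. The field equations are equivalent to $\nabla^a(r^n\nabla_a\zeta)=\lambda r^{n-2}\zeta$.

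**Vector type.** Here $h=2r^2A_aY_i\,dy^adz^i$. The field equations are equivalent to
$$\nabla^b\big(r^{n+2}(dA)_{ba}\big)=mr^nA_a,\qquad\nabla^a(r^nA_a)=0 .$$
Define $\zeta$ by $dA=r^{-n-2}\zeta\,\epsilon$. Then
$$mr^nA_a=\epsilon_{ba}\nabla^b\zeta,\qquad r^{n+2}\nabla^a(r^{-n}\nabla_a\zeta)=m\zeta. \tag{2.2}$$
Conversely, any solution $\zeta$ of the second equation gives a solution $A$ through the first.

**Scalar type.** Here $h=Y(F_{ab}\,dy^ady^b+2r^2F\mathring g)$. For a two-metric $q$ and a function $r$, set
$$\mathfrak m=r^{n-1}(1-r^ar_a),\qquad\mathcal N_{ab}=\nabla_ar_b-\tfrac{n-1}2\,\mathfrak m\,r^{-n}q_{ab}.$$
Then $\nabla_a\mathfrak m=-2r^{n-1}\mathcal N_{ab}r^b$. On the background, $\mathfrak m=1$ and $\mathcal N=0$. Let a dot denote linearization in the direction $\dot q_{ab}=F_{ab}$, $\dot r=rF$. The $ab$, $ai$ and traceless $ij$ field equations are
$$\dot{\mathcal N}_{ab}=\frac{\lambda}{2nr}\big(F_{ab}+2(n-1)Fq_{ab}\big), \tag{2.3}$$
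$$r^{2-n}\nabla^b(r^{n-2}F_{ab})=r\nabla_a(F^c{}_c/r)+2(n-1)\nabla_aF, \tag{2.4}$$
$$F^c{}_c+2(n-2)F=0. \tag{2.5}$$
To recognize (2.3), note that the Einstein tensor $\mathrm E$ of a warped product satisfies $\mathrm E_{ab}-q_{ab}\mathrm E^c{}_c=-\frac nr\mathcal N_{ab}$. Angular derivatives add $\frac{\lambda}{2r^2}\big(F_{ab}-q_{ab}(F^c{}_c+2(n-1)F)\big)$ to $\dot{\mathrm E}_{ab}$.

### 2.2 The scalar master equation

Put
$$G=r^{n-2}F,\qquad C_{ab}=r^{n-2}F_{ab}+(n-2)Gq_{ab},\qquad Z_a=C_{ab}r^b .$$
By (2.4) and (2.5), $C$ is traceless and $\nabla^bC_{ab}=n\nabla_aG$. Hence $\nabla^aZ_a=nG'$, and
$$fC_{ab}=Z_ar_b+Z_br_a-q_{ab}Z_cr^c. \tag{2.6}$$
By (2.3), $\nabla_a\dot{\mathfrak m}=-\frac\lambda n(Z_a+nGr_a)$. So $\zeta:=-\frac n\lambda\dot{\mathfrak m}-2rG$ satisfies
$$Z_a=\nabla_a\zeta-(n-2)Gr_a+2r\nabla_aG. \tag{2.7}$$
Linearizing the definition of $\mathfrak m$ and using (2.7) gives
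$$\dot{\mathfrak m}=(n-1)F+r^{n-1}\big(F_{ab}r^ar^b-2(rF)'\big)=r\zeta'+r\big((n-1)\mu-2f\big)G.$$
Comparing with the definition of $\zeta$, we get
$$2rHG=-\lambda\zeta-nr\zeta'. \tag{2.8}$$

The trace of (2.3) is
$$\Box(rF)-\tfrac12f_rF^c{}_c-r^b\nabla^a(r^{2-n}C_{ab})-(n-1)r^{-n}\dot{\mathfrak m}+nf_rF=\lambda F/r .$$
Inserting (2.7) and the formula for $\dot{\mathfrak m}$ turns this into
$$r\Box G=(n-2)G'+\zeta'/r-\big(2(n-1)\mu+nf-\lambda\big)G/r .$$
The divergence of (2.7) is $\Box\zeta=2(n-2)G'+(n-2)f_rG-2r\Box G$. Eliminating $\Box G$ and using (2.8), we obtain
$$\Box\zeta+\Big(2-\frac{nU}\lambda\Big)\frac{\zeta'}r=\frac U{r^2}\zeta,\qquad U:=\lambda\Big(1-\frac{(n^2-1)\mu}H\Big). \tag{2.9}$$

Note that $nU/\lambda=n+2rH_r/H$. So all three types obey $\rho^2\nabla^a(\rho^{-2}\nabla_a\zeta)=r^{-2}U\zeta$, with the following coefficients.

| type | $\rho$ | $U$ |
|---|---|---|
| tensor | $r^{-n/2}$ | $\lambda$ |
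| vector | $r^{n/2}$ | $m$ |
| scalar | $r^{n/2-1}H$ | as in (2.9) |

The **master function** is $\Phi=\zeta/\rho$. It is gauge invariant. It is obtained from the harmonic coefficients of $h$ by a $\tau$-independent differential operator of order at most two, smooth up to $r=1$. It satisfies $\Box\Phi=W\Phi$, where
$$W=\rho\,\Box(\rho^{-1})+r^{-2}U=r^{-2}\big(\Lambda+\mu\,\sigma(\mu)\big). \tag{2.10}$$
Here $\sigma=n^2/4$ for tensor type and $\sigma=-3n^2/4$ for vector type. For scalar type, $\sigma$ is rational. Since $H\ge\lambda/2$, it and each of its derivatives are bounded on $[0,1]$ uniformly in $\ell\ge2$.

Set $V=fW$. The master equation reads $\partial_-\partial_+\Phi=-V\Phi$, or equivalently
$$L\Phi=\mathcal K\,\partial_\tau\Phi,\qquad L=\partial_rf\partial_r-W,\qquad\mathcal K=2\theta\partial_r+\theta_r+f^{-1}(1-\theta^2)\partial_\tau. \tag{2.11}$$
A *wave* is a smooth solution of (2.11) on $\mathcal Q$, for some mode with $\ell\ge2$. Note that then $\nu\ge3$.

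### 2.3 Low modes and reconstruction

The next lemma is due to [HKW2]. I include a proof on $\mathcal Q$.

**Lemma 3.** The modes with $\ell\le1$ sum to a tensor of the form $\dot g+\mathcal L_Xg$.

*Proof.* *Scalar type, $\ell=0$.* Use coordinates $(v,r)$. Choose $\xi^r=rF$, and integrate $2\partial_r\xi^v=F_{rr}$ from the horizon. Subtracting $\mathcal L_\xi g$ makes $F=F_{rr}=0$. Then $\dot{\mathcal N}_{rr}=0$ says that $\partial_rF_{vr}=0$, so a field $\xi^v(v)\partial_v$ removes $F_{vr}$. Finally, $\dot{\mathfrak m}=r^{n-1}F_{vv}$ is constant.

*Vector type, $\ell=1$.* The first vector equation holds with $m=0$, so $\zeta$ is constant. Thus $A=\frac\zeta{n+1}r^{-n-1}dv+d\eta$ for some $\eta$.

*Scalar type, $\ell=1$.* Here $\mathring\nabla^2Y=-Y\mathring g$. Remove the mixed components by (2.1). Equations (2.3) and (2.4) then hold. The residual gauge solutions have $\xi_a=-r^2\nabla_a\eta$, and they satisfy
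$$F=-\eta-r\eta',\qquad F^c{}_c+2(n-2)F=-2\big(r^2\Box\eta+nr\eta'+(n-2)\eta\big),\qquad\zeta=(n+1)\eta .$$
We arrange (2.5) by solving an inhomogeneous wave equation for $\eta$, after extending its source to the Kruskal plane. Then §2.2 applies with $m=0$, and (2.9) becomes $r^2\Box\zeta+nr\zeta'+(n-2)\zeta=0$. So subtracting the residual solution with $\eta=\zeta/(n+1)$ preserves (2.5) and makes $\zeta=0$. Now (2.6)–(2.8) give $h=0$. ∎

The normal forms of §2.1 lose powers of $r$ at null infinity. An explicit change of gauge repairs this.

**Lemma 4.** Each mode with $\ell\ge2$ is gauge equivalent to a tensor $\check h$ that depends linearly on $\Phi$, commutes with time translation, and satisfies
$$|(r\partial_r)^i\partial_\tau^j\mathring\nabla^k\check h|(\tau,r)\lesssim r^{-n/2}\sum_{i'+j'\le i+3}\ \sup_{[1,r]}\big|(r\partial_r)^{i'}\partial_\tau^{j+j'}\Phi(\tau,\cdot)\big| .$$

*Proof.* For $r\le6$, the normal forms satisfy the estimate by (2.2) and (2.6)–(2.8). Dividing by $f$ in (2.6) costs one derivative, because $C$ is smooth and $f$ has a simple zero.

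It remains to construct a gauge transformation for $r\ge5$, which we then cut off in $5\le r\le6$. Put $\psi=r^{-n/2}\Phi$. Let $\mathcal B$ stand for any linear combination of the functions $(r\partial_r)^i\partial_\tau^j\psi$, $i+j\le2$, with coefficients bounded in $S^0$ polynomially in $\ell$. We need all coefficients of $\check h$ to be of the form $\mathcal B$. This already holds for tensor type.

For vector type, (2.2) gives $mr^nA_\tau=\zeta_\tau-f\zeta_r$ and $mr^nA_r=-\zeta_r$, where $\zeta=r^n\psi$. Take $\eta=\psi/m$. Then $A-d\eta=r^{-1}\mathcal B$, as required.

For scalar type, (2.8) gives $F=\frac n2r\psi_\tau+\mathcal B$. By (2.7), $Z_\tau=\partial_\tau(\zeta+2rG)$ and
$$r^{2-n}Z_r=nr^{2-n/2}\Phi_{\tau r}+\mathcal B=\mathcal B,$$
where the last step uses $2\Phi_{\tau r}=L\Phi$. Since $C_{\tau r}=Z_r$, $C_{rr}=2Z_r/f$ and $C_{\tau\tau}=fZ_r-Z_\tau$, we find
$$F_{rr}=\mathcal B,\qquad F_{\tau r}=\tfrac{n(n-2)}2r\psi_\tau+\mathcal B,\qquad F_{\tau\tau}=\partial_\tau\Big(\tfrac{n(n-2)}2r\psi-r^{2-n}(\zeta+2rG)\Big)+\mathcal B .$$
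Take
$$\eta=\tfrac n2\psi,\qquad\xi_\tau=\tfrac{n(n-2)}4r\psi-\tfrac12r^{2-n}(\zeta+2rG),\qquad\xi_r=\tfrac{n(n-2)}2r\psi+\tfrac n2\partial_r(r^2\psi).$$
Then $\xi_\tau=-\frac n2r^2\psi_\tau+r\mathcal B$ and $\xi_r=r\mathcal B$, with remainders of first order. The Christoffel symbols of $q$ lie in $S^{-2}$. Hence
$$2\nabla_{(a}\xi_{b)}=F_{ab}+\mathcal B,\qquad\xi_a+r^2\nabla_a\eta=r\mathcal B,\qquad\xi^ar_a/r=F+\mathcal B .$$
Subtracting (2.1) finishes the proof. ∎

## 3. The stationary operator

**Lemma 5.** For each mode there is a smooth $\varphi>0$ on $[1,\infty)$ with $L\varphi=0$ and $r^{-\nu}\varphi\to1$. This asymptotic relation may be differentiated.

*Proof.* We first find $y>0$ in $S^{n/2}$ with $Ly<0$. For tensor and vector type, take $y=1/\rho$. For scalar type we follow [IK] and take $y=r^{-\ell}/\rho$. Then (2.9) gives
$$-\frac{r^2Ly}y=\ell\Big[(n-1)\mu-(\ell-1)f+(\ell-1+n\mu)\frac U\lambda\Big]$$
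$$=\frac{\ell\mu}H\Big[(\ell-1)\big(n^2+(3\ell-2)n+(\ell-1)^2\big)+\tfrac12\ell n(n+1)\mu\Big]>0 .$$

The point $r=1$ is a regular singular point of $L$ with exponents $0,0$. Let $\varphi$ be a smooth solution with $\varphi(1)>0$. The Wronskian $fy^2(\varphi/y)_r$ vanishes at $r=1$ and has derivative $-\varphi Ly$. Hence $\varphi$ stays positive, and the Wronskian is strictly increasing.

Infinity is also a regular singular point, with solutions asymptotic to $r^\nu$ and $r^{1-\nu}$. If $\varphi$ were the decaying solution, the Wronskian would be $O(r^{n/2-\nu})$ and would tend to zero. So $\varphi$ grows like $r^\nu$. ∎

In particular, $L$ is injective on smooth functions that are $o(r^\nu)$.

**Lemma 6.** (i) Fix $s$. For all modes with $1-\nu<s<\nu$, the map $L:S^s\to S^{s-2}$ is invertible, with bounds polynomial in $\ell$. Its inverse is
$$L^{-1}u(r)=-\varphi(r)\int_r^\infty\frac1{f\varphi^2}(y)\int_1^y\varphi u\,dr'\,dy. \tag{3.1}$$

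(ii) Fix $\nu_0\ge3$, and let $\nu\ge\nu_0$ and $T\ge1$. Suppose $|(r\partial_r)^iu|\le r^{-2}\min\{(r/T)^{\nu_0+1/2},\,r/T\}$ for $i\le N$. Then $|(r\partial_r)^iL^{-1}u|\lesssim(r/T)^{\nu_0}$ for $i\le N$.

*Proof.* For a single mode we have $\varphi\simeq r^\nu$, so (3.1) gives the undifferentiated bound in (i). In (ii) it gives
$$|L^{-1}u|\le Cr^{\nu_0}\int_0^\infty y^{-\nu_0-1}\min\{(y/T)^{\nu_0+1/2},y/T\}\,dy=C'(r/T)^{\nu_0}.$$

For uniformity in $\ell$, fix one admissible mode, with operator $L_*$ and potential $W_*$. By (2.10), all but finitely many modes have $W\ge W_*$. For these, put $\psi=L^{-1}u$ and $\psi_*=-L_*^{-1}|u|\ge0$. The functions $\chi=\psi_*\pm\psi$ satisfy
$$\big(f\varphi^2(\chi/\varphi)_r\big)_r=\varphi L\chi\le0 .$$
Since $f(1)=0$, the quotient $\chi/\varphi$ is nonincreasing. It tends to zero, so $|\psi|\le\psi_*$.

Derivative bounds follow from $(f\psi_r)_r=u+W\psi$. On $[1,2]$, integrate from $r=1$ and divide by $f$. On intervals $[r,2r]$ with $r\ge2$, interpolate to bound $\psi_r$ and then differentiate the equation. ∎

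## 4. Energy estimates

For a wave $\Phi$, define
$$E_p^N[\Phi](\tau)=\sum_{i+j\le N}\int_1^\infty r^p\big|\partial_r(r\partial_r)^i\partial_\tau^j\Phi\big|^2dr+\sum_{j\le N}\int_1^2|\partial_\tau^j\Phi|^2dr .$$
Hardy's inequality gives $\int_1^\infty r^{p-2}\Phi^2dr\le CE_p^0$ for $p<1$. We will use the identity
$$\partial_-\big(x^p(\partial_+\Phi)^2\big)+\partial_+\big(x^pV\Phi^2\big)+px^{p-1}(\partial_+\Phi)^2-(x^pV)_x\Phi^2=0. \tag{4.1}$$

**Lemma 7 (Morawetz estimate).** In every dimension, for every $R\ge2$ and $\tau_1\ge0$,
$$\int_{\tau_1}^\infty\Big(\int_1^R\Phi^2dr+\int_{3/2}^R\Phi_x^2\,dr\Big)d\tau\lesssim E_0^1(\tau_1).$$

*Proof.* *Large $\ell$.* By (2.10), $V\ge fr^{-2}$ and
$$-V_x=fr^{-3}\big[\Lambda(2-(n+1)\mu)+O(1)\big].$$
Let $x_P$ be the point where $(n+1)\mu=2$, and put $b=\tanh(n(x-x_P))$. Then $b_x>0$ and $b_{xxx}(x_P)<0$. The derivatives of $b$ are $O(fr^{-3})$, since $f\simeq e^{(n-1)x}$ near the horizon. So for large $\ell$,
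$$-bV_x-\tfrac12b_{xxx}\ge fr^{-3}\big(c\Lambda b^2-C|b|+c\big)\ge\tfrac c2fr^{-3}.$$

Multiplying the equation by $2b\Phi_x+b_x\Phi$ gives
$$\partial_tJ^t+\partial_xJ^x+2b_x\Phi_x^2-(bV_x+\tfrac12b_{xxx})\Phi^2=0,$$
where
$$J^t\mp J^x=\pm b(\partial_\pm\Phi)^2+b_x\Phi\,\partial_\pm\Phi\mp(bV+\tfrac12b_{xx})\Phi^2 .$$
The conserved energy current has $J_0^t\mp J_0^x=(\partial_\pm\Phi)^2+V\Phi^2$. So $J+CJ_0$ is future causal for a large constant $C$. Integrate over $\{\tau\ge\tau_1,\ t+|x|\le s\}$ and let $s\to\infty$. The initial flux is $\lesssim E_0^1(\tau_1)$, which proves the claim.

*The remaining modes.* There are finitely many, so constants may depend on the mode. Put
$$w=\varphi_x/\varphi,\qquad\Pi=\Phi_x-w\Phi,\qquad\mathsf e=\Phi_t^2+\Pi^2,\qquad\mathsf j=2\Phi_t\Pi .$$
Since $V=w_x+w^2$, we have $\Phi_{tt}=(\partial_x+w)\Pi$ and $\Pi_t=(\partial_x-w)\Phi_t$. Therefore
$$\partial_\tau(\mathsf e+\theta\mathsf j)=f\partial_r\mathsf j,\qquad\partial_\tau(\mathsf j+\theta\mathsf e)=f\partial_r\mathsf e+2w(\Pi^2-\Phi_t^2). \tag{4.2}$$
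Let $\mathcal E(\tau)=\int_{\Sigma_\tau}(\mathsf e+\theta\mathsf j)\,dx$ and $\mathcal I(r)=\int_{\tau_1}^{\tau_2}\mathsf e\,d\tau$. We have
$$|\mathsf j+\theta\mathsf e|\le\mathsf e+\theta\mathsf j=(f\Phi_r-w\Phi)^2+(1-\theta^2)\Phi_\tau^2 .$$
As $w=O(f/r)$, it follows that $\mathcal E\le CE_0^1$.

On the horizon, $\mathsf e=\mathsf j$. The first identity in (4.2) thus gives $\mathcal E(\tau_2)+\mathcal I(1)\le\mathcal E(\tau_1)$. Here we truncate by a ray $v=\text{const}$ and discard its nonnegative flux. The second identity then gives
$$\mathcal I(r)\le2\mathcal E(\tau_1)+2\int_1^r\frac{|\varphi_r|}\varphi\,\mathcal I\,dr' .$$
By Grönwall's inequality, for every $R'$,
$$\sup_{r\le R'}\int_{\tau_1}^\infty(\Phi_t^2+\Pi^2)\,d\tau\le C_{R'}E_0^1(\tau_1). \tag{4.3}$$

It remains to bound $\Phi$ itself. At infinity, $w\sim\nu/x$ and $V\sim\nu(\nu-1)/x^2$. So we can fix $x_0$ in $\{r\ge5\}$ with $w^2>V>0>V_x$ on $[x_0,\infty)$. Integrate (4.1) with $p=0$ over $x\ge x_0$, truncating as before. This gives
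$$\int_{\tau_1}^{\tau_2}\big((\partial_+\Phi)^2-V\Phi^2\big)\big|_{x_0}\,d\tau\le CE_0^1(\tau_1).$$
Now $\partial_+\Phi=w\Phi+\Phi_t+\Pi$ and $w^2>V$. So (4.3) yields $\int_{\tau_1}^\infty\Phi^2|_{x_0}\,d\tau\le CE_0^1(\tau_1)$.

Finally, $f\partial_r(\Phi/\varphi)=(\Pi+\theta\Phi_t)/\varphi$. Integrating from $x_0$ and using (4.3), we get
$$\int_{\tau_1}^\infty\Phi^2d\tau\le C(1+x^2)E_0^1(\tau_1)\qquad(1<r\le R).$$
The function $x^2$ is integrable in $r$ on $[1,R]$, and $\Phi_x=\Pi+w\Phi$. The lemma follows. ∎

**Lemma 8.** For $0<p<2$ and each $N$ there is $N'$ such that, for $\tau_1\le\tau_2$,
$$E_p^N(\tau_2)+\int_{\tau_1}^{\tau_2}E_{p-1}^N\,d\tau\lesssim E_p^{N'}(\tau_1).$$

*Proof.* We apply each step below to every $\partial_\tau^j\Phi$.

*The region $\frac32\le r\le R$.* Lemma 7 bounds $\partial_\tau^j\Phi$ and $\partial_r\partial_\tau^j\Phi$ in spacetime $L^2$. Equation (2.11) then bounds all higher derivatives. The fundamental theorem of calculus in $\tau$ gives the bounds on $\Sigma_{\tau_2}$. It also bounds $\int_1^2|\partial_\tau^j\Phi|^2dr$ there.

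*Near the horizon.* For $r\le2$, the function $\Theta=\partial_r^{i+1}\Phi$ satisfies
$$2\partial_\tau(\Theta^2)+\partial_r(f\Theta^2)+(2i+1)f_r\Theta^2\lesssim|\Theta|\sum_{k\le i}|\partial_r^k\Phi| .$$
Multiply by a cutoff supported in $[1,2)$ and equal to $1$ on $[1,\frac32]$, and integrate. We have $f(1)=0$ and $f_r\ge c>0$, and the cutoff errors are already controlled. Cauchy–Schwarz and induction on $i$, starting from Lemma 7, give the estimate.

*Near infinity.* By (2.10), $V>0$ and $-(x^pV)_x\ge cx^{p-3}$ beyond a radius independent of $\ell$. Multiply (4.1) by a cutoff to this region and integrate, again truncating by a ray $v=\text{const}$. This bounds the flux of $x^p(\partial_+\Phi)^2$, and the spacetime integral of $x^{p-1}(\partial_+\Phi)^2+x^{p-3}\Phi^2$.

For $i\ge1$, the function $\Theta=\partial_+^{i+1}\Phi$ satisfies $\partial_-\Theta=-\partial_+^i(V\Phi)$. Cauchy–Schwarz gives
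$$\partial_-(x^{p+2i}\Theta^2)+x^{p+2i-1}\Theta^2\lesssim\sum_{k\le i}x^{p+2k-3}(\partial_+^k\Phi)^2 .$$
The right side is controlled by induction on $i$. Since $\partial_+=f\partial_r$ in this region, the proof is complete. ∎

**Lemma 9.** Let $0<\varepsilon<\frac12$ and $p=1+2\varepsilon$. For all $i,j$ there is $N$ such that
$$|(r\partial_r)^i\partial_\tau^j\Phi|\lesssim T^{-j-\varepsilon}E_p^N[\Phi](0)^{1/2}.$$

*Proof.* For $r\ge5$ we have $2\partial_r\partial_\tau\Phi=L\Phi$. With Hardy's inequality, this gives $E_p^N[\partial_\tau\Phi]\lesssim E_{p-2}^{N+1}[\Phi]$.

Put $\mathcal F_{2j}=E_p[\partial_\tau^j\Phi]$ and $\mathcal F_{2j+1}=E_{p-1}[\partial_\tau^j\Phi]$. We suppress the orders $N$, which increase by a finite amount at each step. Lemma 8, applied with $p$ and with $p-1$, gives
$$\mathcal F_k(\tau_2)+\int_{\tau_1}^{\tau_2}\mathcal F_{k+1}\,d\tau\lesssim\mathcal F_k(\tau_1).$$
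Hence $\tau\mathcal F_{k+1}(\tau)\lesssim\int_{\tau/2}^\tau\mathcal F_{k+1}\lesssim\mathcal F_k(\tau/2)$. By induction, $\mathcal F_k(\tau)\lesssim T^{-k}\mathcal F_0(0)$.

Let $\Theta=(r\partial_r)^i\partial_\tau^j\Phi$. Splitting $\int|\Theta_r|\,dr$ at $r=T$ and using Cauchy–Schwarz, we get
$$\sup_r|\Theta|\lesssim T^{1-p/2}\mathcal F_{2j+1}^{1/2}+T^{(1-p)/2}\mathcal F_{2j}^{1/2}\lesssim T^{-j-\varepsilon}\mathcal F_0(0)^{1/2}.\qquad∎$$

We next allow data that grow like $r^a$. A dyadic decomposition gives the exact exponent.

**Proposition 10.** Let $0<a\le1$, and let $\Psi$ be a wave with $\|\Psi\|_{-a,N}<\infty$ for all $N$. For all $i$ and all integers $j>a$, there is $N$ such that
$$|(r\partial_r)^i\partial_\tau^j\Psi|\lesssim T^{a-j}\|\Psi\|_{-a,N}.$$

*Proof.* Normalize the norm to $1$. Take $\chi\in C_c^\infty(1,4)$ with $\sum_{M\in2^{\mathbb Z}}\chi(r/M)=1$. For dyadic $M\ge8$, let $\Psi_M$ be the wave that equals $\chi(r/M)\Psi$ on the outgoing ray $\{\tau=0,\ r\ge5\}$ and vanishes to the past of the ingoing ray through $(0,5)$. This is a characteristic initial value problem with smooth coefficients in Kruskal coordinates. So $\Psi_M$ exists and is smooth on $\mathcal Q$. The sum $\sum_M\Psi_M$ is locally finite, by finite speed of propagation.

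On $\Sigma_0$, all derivatives of $\Psi_M$ vanish for $r\le M$. Integrating $2\partial_r\partial_\tau^{k+1}\Psi_M=L\partial_\tau^k\Psi_M$ from $r=M$ gives, by induction on $k$,
$$|\partial_\tau^k\Psi_M|\lesssim M^{a-k},\qquad|\partial_r(r\partial_r)^i\partial_\tau^k\Psi_M|\lesssim M^{a-k+1}r^{-2}\qquad\text{on }\Sigma_0 .$$
Fix $0<\varepsilon<\min\{\frac12,j-a\}$. Then $E^N_{1+2\varepsilon}[\partial_\tau^k\Psi_M](0)^{1/2}\lesssim M^{a-k+\varepsilon}$. Applying Lemma 9 to $\Psi_M$ and to $\partial_\tau^j\Psi_M$ gives
$$|(r\partial_r)^i\partial_\tau^j\Psi_M|\lesssim\min\{M^{a+\varepsilon}T^{-j-\varepsilon},\ M^{a-j+\varepsilon}T^{-\varepsilon}\}.$$
Use the first bound for $M\le T$ and the second for $M>T$. The sum over $M$ is $\lesssim T^{a-j}$.

The remainder $\Psi-\sum_M\Psi_M$ vanishes on $\Sigma_0$ for $r\ge16$. The same integration, from $r=5$, bounds its initial energies. By Lemma 9 it contributes $\lesssim T^{-j-\varepsilon}$. ∎

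## 5. Time integrals and the upper bound

Suppose $\Phi$ is a wave and $\mathcal K\Phi(0,\cdot)\in S^{s-2}$ with $1-\nu<s<\nu$. By (2.11),
$$\Psi=L^{-1}\big(\mathcal K\Phi(0,\cdot)\big)+\int_0^\tau\Phi\,d\tau'$$
is a wave with $\partial_\tau\Psi=\Phi$. Since $\mathcal K=2\partial_r$ for $r\ge5$, Lemma 6 gives
$$\|\Psi\|_{\kappa-1,N}\lesssim\|\Phi\|_{\kappa,N'}\qquad(1-\nu<\kappa<\nu). \tag{5.1}$$

For localized data we can integrate more often than (5.1) alone permits. For a fixed mode, put
$$(K,a)=(\nu+\tfrac12,\tfrac12)\ \text{ if $n$ is odd},\qquad(K,a)=(\nu+\delta+1,1)\ \text{ if $n$ is even}. \tag{5.2}$$
Then $K$ is an integer and $K-a=\nu+\delta$.

**Lemma 11.** There are functions $e_1,\dots,e_K$ on $[5,\infty)$ and a constant $c_*$ such that
$$Le_1=0,\qquad r^{\nu-1}e_1\to1,\qquad Le_k=2\partial_re_{k-1}\quad(2\le k\le K),$$
$$e_k\in S^{a-1/4}\quad(k<K),\qquad e_K-c_*r^a\in S^{a-1/4}.$$
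If $n$ is odd or $n=2$, then $c_*\ne0$. If $n\ge4$ is even and $\ell=2$, then $c_*\neq0$ for at least one of the vector and tensor types.

*Proof.* If $n$ is odd or $n=2$, let $y=r$. Otherwise let $y=x$, normalized so that
$$x=r\Big(1-\frac\mu{n-2}-\frac{\mu^2}{2n-3}-\cdots\Big). \tag{5.3}$$
Write $e=\sum_ke_k\omega^{k-1}$ with a formal variable $\omega$, and work modulo $\omega^K$. The recursion becomes $\mathcal Pe=\mathcal Re$, where
$$\mathcal P=\partial_y^2-2\omega\partial_y-\Lambda y^{-2},\qquad\mathcal R=\begin{cases}\partial_r\mu\partial_r+r^{-2}\mu\sigma,&y=r,\\V-\Lambda x^{-2}\in v_1x^{-n-1}+v_2x^{-2n}+S^{1-3n},&y=x,\end{cases}$$
and $v_1,v_2$ are constants.

It suffices to solve this for large $r$, up to an error whose $\omega^{k-1}$ coefficient lies in $S^{k-\nu-\delta-9/4}$. Indeed, $k-\nu-\delta-\frac14$ never equals $\nu$ or $1-\nu$. So variation of parameters removes the errors successively, with corrections in $S^{k-\nu-\delta-1/4}\subset S^{a-1/4}$.

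*Leading order.* Put $e^0=\sum_{k=1}^{\lceil\nu\rceil}c_ky^{k-\nu}\omega^{k-1}$, where
$$c_1=1,\qquad(k-1)(k-2\nu)c_k=2(k-1-\nu)c_{k-1}.$$
All these $c_k$ are nonzero. For odd $n$, $e^0$ is already a sufficient approximation, and $c_*=c_K\ne0$. For even $n$, $e^0$ is a polynomial in $\omega$ and $1/y$, and $\mathcal Pe^0=0$ exactly. Assume from now on that $n$ is even, and set $c_k=0$ outside $1\le k\le\nu$.

*The logarithmic correction.* Let $Q=\sum_{k=1}^{K-1}q_ky^{k-\nu-\delta-2}\omega^{k-1}$. We solve $\mathcal P\hat e=Q$ by the ansatz
$$\hat e=\sum_{k=1}^K\alpha_ky^{k-\nu-\delta}\omega^{k-1}+\beta\,\omega^\delta e^0\log y .$$
With $k'=k-\delta$ and $\alpha_0=q_K=0$, the equations are
$$(k'-1)(k'-2\nu)\alpha_k-2(k'-1-\nu)\alpha_{k-1}+\beta\big[(2k'-2\nu-1)c_{k'}-2c_{k'-1}\big]=q_k .$$
These determine $\alpha_k$ successively, except at $k=\delta+1$. There we put $\alpha_{\delta+1}=0$, and the equation gives
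$$(1-2\nu)\beta=q_{\delta+1}-2\nu\alpha_\delta .$$
Thus $\beta=\beta(Q)$ is linear in $Q$. It vanishes if $\mathcal P\hat e=Q$ has a solution of the above form without logarithm. The last equation gives
$$c_*=\alpha_K=-2\beta c_\nu/\Lambda .$$

*The case $n=2$.* Take $Q=(\partial_rr^{-1}\partial_r+\sigma(0)r^{-3})e^0$. Then $e^0+\hat e$ is a sufficient approximation. We have
$$c_2=1,\qquad2\nu\alpha_1=q_1=\nu^2-1+\sigma(0),\qquad q_2=\nu^2-2\nu+\sigma(0).$$
So $\beta=1$.

*The case of even $n\ge4$.* If $\psi_{xx}=u\psi$, then for any function $b$,
$$(\partial_x^2-u)(b\psi_x-\tfrac12b_x\psi)=(2b_xu+bu_x-\tfrac12b_{xxx})\psi .$$
Apply this to $\psi=\exp(-\omega x)\,e^0$ and $u=\Lambda x^{-2}+\omega^2$. We get
$$\mathcal P\big(b(\partial_x-\omega)e^0-\tfrac12b_xe^0\big)=(\mathcal Mb)\,e^0,$$
where $\mathcal M$ is linear and
$$\mathcal Mx^{-j}=\tfrac12(j+1)\big((j+1)^2-(2\nu-1)^2\big)x^{-j-3}-2j\omega^2x^{-j-1}. \tag{5.4}$$

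The first coefficient in (5.4) is nonzero for $j=0,2,\dots,n-2$, and the second vanishes for $j=0$. So $x^{-n-1}=\mathcal Mb$ for a combination $b$ of the monomials $\omega^{n-2-j}x^{-j}$. Hence $\mathcal Pe^1=x^{-n-1}e^0$ has a solution $e^1$ that is a polynomial in $\omega$ and $1/x$. Its $\omega^{k-1}$ coefficient is a multiple of $x^{k-\nu-n+1}$. In other words, no logarithm arises at first order in the mass.

Take $Q=v_2x^{-2n}e^0+v_1^2x^{-n-1}e^1$. Then $e^0+v_1e^1+\hat e$ is a sufficient approximation, and
$$\beta=\beta_2v_2+\beta_1v_1^2,$$
where $\beta_1$ and $\beta_2=\beta(x^{-2n}e^0)$ depend only on $n$ and $\nu$.

For odd $j\ge1$, both coefficients in (5.4) are nonzero. So $x^{-2n}=\mathcal Mb+d\,\omega^\delta x^{-2}$, with $b$ a polynomial and $d\ne0$. It follows that $\beta_2=d/(1-2\nu)\ne0$.

For vector and tensor type, $\sigma$ is constant. Inserting (5.3) into $V=fr^{-2}(\Lambda+\sigma\mu)$ gives
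$$v_1=\sigma-\frac{n\Lambda}{n-2},\qquad v_2=-\frac{2n-1}{n-2}(v_1+v_0),\qquad v_0:=\frac{(n-1)^2\Lambda}{(n-2)(2n-3)} .$$
For $\ell=2$ we have $\Lambda=(n+2)(n+4)/4$, and the two values of $v_1$ are
$$v_T=-\frac{2n(n+1)}{n-2},\qquad v_V=-\frac{n(n^2+2)}{n-2}.$$
Suppose $\beta=0$ for both types. Then $v_2/v_1^2$ is the same for both, which forces $1+v_0(v_T^{-1}+v_V^{-1})=0$. That is,
$$(n-1)^2(n+2)(n+4)(n^2+2n+4)=8n(n+1)(2n-3)(n^2+2).$$
The odd number $n-1$ is coprime to $8n(n+1)(2n-3)$. So it divides $n^2+2$, and hence divides $3$. Thus $n=4$. But then the two sides are $12096$ and $14400$, a contradiction. ∎

**Proposition 12.** Fix $\kappa>0$ and $\nu_0\ge3$. Let $\Phi$ be a wave with $\nu\ge\nu_0$ and all $\|\Phi\|_{\kappa,N}$ finite. Assume either that $\kappa<\nu$, or that $\kappa\le\nu+\delta$ and $\Phi(0,r)=0$ for $r\ge R$. Then for all $i,j$ there is $N$ such that
$$|(r\partial_r)^i\partial_\tau^j\Phi|\lesssim\|\Phi\|_{\kappa,N}\,T^{-\kappa-j}\min\{r/T,1\}^{\nu_0}. \tag{5.5}$$
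In the second case the constant may depend on $R$.

*Proof.* Write $(5.5)_s$ for this estimate, for all $i$ and $j$, with $\nu_0$ replaced by $s$. We first prove $(5.5)_0$.

If $\kappa<\nu$, choose the integer $k$ with $0<k-\kappa\le1$. Apply (5.1) $k$ times, and then apply Proposition 10 with $a=k-\kappa$.

Only finitely many modes have $\nu\le\kappa$, so we may treat them one at a time. Let $\Psi_k$ be the successive time integrals of $\Phi$. We claim that they exist for $k\le K$, and that
$$\Psi_k(0,r)=\sum_{j=0}^{k-1}I_j\,e_{k-j}(r)\qquad(r\ge R), \tag{5.6}$$
with constants $I_j$ bounded by the data norm. For $k=1$, this follows from (3.1), which also gives
$$I_0=-\frac1{2\nu-1}\int_1^\infty\varphi\,\mathcal K\Phi(0,r)\,dr. \tag{5.7}$$
Suppose (5.6) holds for some $k<K$. Lemma 6 with $s=2$ produces $\Psi_{k+1}$ with data in $S^2$. On $r\ge R$, the function $\Psi_{k+1}(0,\cdot)-\sum_{j<k}I_je_{k+1-j}$ is annihilated by $L$ and is $o(r^\nu)$. So it equals $I_ke_1$, and evaluation at one point bounds $I_k$. This proves the claim.

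By (5.6) and Lemma 11, Proposition 10 applies to $\Psi_K$. Since $K-a=\nu+\delta\ge\kappa$, we obtain $(5.5)_0$.

Now assume $(5.5)_s$ for some $s\ge0$, and normalize the data norm to $1$. The function $u=\mathcal K\partial_\tau^{j+1}\Phi$ satisfies
$$|(r\partial_r)^iu|\lesssim T^{-\kappa-j}\,r^{-2}\min\{(r/T)^{s+1},\,r/T\}.$$
By (2.11) and the injectivity of $L$, we have $\partial_\tau^j\Phi=L^{-1}u$. So Lemma 6(i), together with $(5.5)_0$, gives $(5.5)_{s'}$ whenever $1\le s'\le s+1$ and $s'<\nu_0$. After finitely many steps we reach $s=\nu_0-\frac12$. Lemma 6(ii) then gives (5.5). ∎

## 6. The leading term

We use Wiener's Tauberian theorem in the following form [R, Ch. 9]. *If $k\in L^1(\mathbb R)$ has nowhere vanishing Fourier transform, $b\in L^\infty(\mathbb R)$, and $k*b=0$, then $b=0$.*

**Proposition 13.** Let $\Phi$ be a wave with $\Phi(0,r)=0$ for large $r$, and put $P=2\nu+\delta$. Then for each $r\ge1$,
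$$\lim_{\tau\to\infty}\tau^P\Phi(\tau,r)=(-1)^K2^{\nu-a}\,\frac{\Gamma(P)\Gamma(\nu)\Gamma(\nu+a)}{\Gamma(2\nu)\Gamma(a)\Gamma(\nu-a)}\;c_*I_0\,\varphi(r),$$
with $K,a$ from (5.2), $c_*$ from Lemma 11, and $I_0$ from (5.7).

*Proof.* Put $\kappa=\nu+\delta=K-a$ and $u=\Phi/\varphi$. Proposition 12 with $\nu_0=\nu$ gives the first of the bounds
$$|(r\partial_r)^i\partial_\tau^ju|\le CT^{-\kappa-j}\max\{T,r\}^{-\nu},\qquad|\partial_r\partial_\tau^ju|\le CT^{-P-1-j}. \tag{6.1}$$
The second follows from the identity $f\varphi^2u_r=\int_1^r\varphi\,\mathcal K\Phi_\tau\,dr'$.

*Step 1: a moment identity.* For $1\le k\le K$, consider
$$\frac{(-1)^k}{(k-1)!}\int_\tau^\infty(\tau'-\tau)^{k-1}\Phi(\tau',r)\,d\tau' .$$
By (6.1) and $0<a<\nu$, these integrals converge with all derivatives, define waves, and are $O(r^a)$ at $\tau=0$. By induction and the injectivity of $L$, they equal the $\Psi_k$ of (5.6). Hence
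$$\lim_{r\to\infty}r^{-a}\int_0^\infty\tau^{K-1}\Phi(\tau,r)\,d\tau=(-1)^K(K-1)!\,c_*I_0=:I_*. \tag{6.2}$$

*Step 2: rescaling.* Put $u_s(\tau,r)=s^Pu(s\tau,sr)$. By (6.1), every sequence $s\to\infty$ has a subsequence along which $u_s\to u_\infty$ in $C^\infty_{\rm loc}((0,\infty)^2)$.

By the second bound in (6.1), $u_\infty$ and its $\tau$-derivatives extend to locally Lipschitz functions up to $r=0$. The trace $A(\tau)=u_\infty(\tau,0)$ is smooth, and $|A|\le C\tau^{-P}$. The same bound shows that, for fixed $r$,
$$s^Pu(s,r)=u_s(1,r/s)\to A(1).$$
It therefore suffices to identify $A$.

In the variables $t=\tau+r$ and $r$, the limit solves
$$u_{tt}=u_{rr}+2\nu r^{-1}u_r\qquad(0<r<t).$$
Poisson's formula gives a solution with the same trace. We claim that the two agree:
$$u_\infty(\tau,r)=\frac1{B(\nu,\nu)}\int_0^1A(\tau+2ry)\,\big(y(1-y)\big)^{\nu-1}dy, \tag{6.3}$$
where $B$ is the beta function. Let $d$ be the difference. Then $d$ and $d_t$ vanish at $r=0$. So does $d_r$, because $r^{2\nu}d_r=\int_0^rr'^{2\nu}d_{tt}\,dr'$. Also,
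$$\partial_r(d_t^2+d_r^2)\le2\partial_t(d_td_r).$$
So $\int_{t_1+r}^{t_2-r}(d_t^2+d_r^2)\,dt$ is nonincreasing in $r$ whenever $0<t_1<t_2$. Hence $d=0$.

*Step 3: the Tauberian argument.* By dominated convergence, (6.2) becomes
$$r^{\nu-a}\int_0^\infty\tau^{K-1}u_\infty(\tau,r)\,d\tau=I_*\qquad\text{for all }r>0 .$$
Write $A(\tau)=\tau^{-P}b(\log\tau)$, so that $b$ is bounded and continuous. Insert (6.3) and substitute $\tau=rz$:
$$\int_0^1\!\!\int_0^\infty b\big(\log r+\log(z+2y)\big)\,\frac{z^{K-1}(y(1-y))^{\nu-1}}{(z+2y)^P}\,dz\,dy=B(\nu,\nu)\,I_* .$$
The left side is the convolution of $b$ with an $L^1$ kernel. Replacing $b(\cdot)$ by $\exp(i\xi\,\cdot)$ and using $P-K=\nu-a$, we find that the Fourier transform of the kernel is
$$2^{a-\nu+i\xi}\,B(K,\nu-a-i\xi)\,B(a+i\xi,\nu).$$
This never vanishes, since $\Gamma$ has no zeros. By Wiener's theorem, $b$ equals the constant
$$\frac{2^{\nu-a}B(\nu,\nu)\,I_*}{B(K,\nu-a)\,B(a,\nu)} .$$
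This value does not depend on the subsequence, and it equals the coefficient of $\varphi$ in the statement. ∎

For example, when $D=4$ and $\ell=2$ we get
$$\tau^7\Phi\to-\tfrac{32}5\,\varphi\int_1^\infty\varphi\,\mathcal K\Phi(0,r)\,dr$$
for both the axial and the polar master function.

## 7. Proofs of the theorems

**Proof of Theorem 1.** Apply Lemma 3 to the modes with $\ell\le1$, and Lemma 4 to the others.

For $\ell\ge2$, each gauge field is a differential expression in the harmonic coefficients of $h$, with bounds polynomial in $\ell$. Since $h$ is smooth, these coefficients decrease rapidly in $\ell$, locally uniformly with all derivatives. So the series for $X$ and $\check h$ converge in $C^\infty_{\rm loc}$.

In both cases (a) and (b), Proposition 12 applies to every mode with $\nu_0=\frac n2+2$. Combined with Lemma 4, it bounds the derivative in question of each mode of $\check h$ by
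$$C\ell^C\,\|\Phi\|_{\kappa,N}\;r^{-n/2}\,T^{-\kappa-j}\min\{r/T,1\}^{n/2+2}.$$
The number of modes of degree $\ell$ is polynomial in $\ell$. So after increasing $N$, we can sum over the modes. This gives the stated estimate. ∎

**Proof of Theorem 2.** For the modes with $\ell\ge3$, repeat the last argument with $\nu_0=\frac n2+3$. Their sum is $O(\tau^{-P_D-1})$ in $C^\infty_{\rm loc}$.

For $\ell=2$ we have $2\nu+\delta=P_D$. By Propositions 12 and 13, the translates $s^{P_D}\Phi(s+\tau,r)$ converge in $C^\infty_{\rm loc}$ to a nonzero constant times $c_*I_0\varphi$. Applying Lemma 4 to differences of translates shows that $s^{P_D}\check h(s+\tau,\cdot)$ also converges. The limit $h_\infty$ is a stationary solution. It vanishes exactly when $c_*I_0=0$ for every mode with $\ell=2$.

By Lemma 11, some vector or tensor mode with $\ell=2$ has $c_*\ne0$. The segment $\Sigma_0\cap\{3<r<4\}$ lies in a slice $t=\text{const}$. On that slice, prescribe $\Phi=0$ and let $\Phi_t$ be a nonzero, nonnegative bump function supported in the segment. The resulting wave vanishes on the rest of $\Sigma_0$, and $I_0\ne0$ by (5.7). By §2.1, it is the master function of a smooth solution $h$. This solution has localized data and $h_\infty\neq0$.

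Finally, $h-\dot g'-\mathcal L_{X'}g$ has the same master functions as $h$. At each point $(\tau,r)$, these are bounded by a constant, independent of $\tau$, times the derivatives of order at most two of that tensor on the sphere. If $h_\infty\ne0$, then for some mode $\tau^{P_D}\Phi(\tau,r)$ has a nonzero limit at every $r\ge1$, because $\varphi>0$. This proves the lower bound. ∎
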